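# No ballistic motion for a heavy impurity in a one-dimensional Fermi gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** An impurity coupled to a one-dimensional Fermi gas by a contact interaction is integrable when its mass equals that of the fermions. For unequal masses its Drude weight has long been expected to vanish at nonzero temperature. We prove this for every impurity heavier than the fermions, however slightly, at any nonzero temperature, any density, and any nonzero coupling of either sign. More generally, the infinite system seen from the impurity has no bounded conserved quantities other than constants, and it returns to equilibrium in the time average. The argument uses a single very fast fermion as a probe and needs no small parameter in the Hamiltonian. The light impurity remains open.

## 1. Introduction

A foreign atom in a tube of ultracold gas is about the simplest setting in which to ask where friction comes from. The Hamiltonian is known, there is no outside bath, and the motion of the atom can be followed in the laboratory [1]. One would like to know whether the atom eventually forgets its initial velocity.

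In one dimension the answer is thought to depend on a mass ratio. Castella, Zotos and Prelovšek [2] studied a particle in a lattice Fermi gas. At equal masses the Bethe ansatz gave a nonzero Drude weight $D$, signalling ballistic motion, while for unequal masses small systems suggested that $D\to0$. Lamacraft and Moore [3, Sec. 3] took the continuum model as their main example of the relation between integrability and transport. They observed that the lowest order diffractive amplitude vanishes at equal masses, and suggested that avoided level crossings may give $D=0$ otherwise.

Much has been learned about the integrable point [4], and kinetic theory describes the mobility away from it [5]. Neither settles the question. By Mazur's inequality, one overlooked conserved quantity would suffice to make $D$ nonzero [6]. There are now proofs that many spin chains lack *local* conserved quantities [7], but the XXZ chain shows that ballistic transport can rest on quantities that are not strictly local [8]. Rigorous work on return to equilibrium [9] and on quantum Brownian motion [10] uses weak coupling, and in the latter case three or more dimensions. At zero temperature, moreover, an impurity of unequal mass really can move forever [11].

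Here we prove that $D=0$ for a heavy impurity in the model of Ref. [3]. We know of no earlier proof for any choice of its parameters.

The idea is easily stated. A conserved quantity $Q$ attached to the impurity cannot notice a fermion that is very far away. It therefore commutes with the operators that create incoming and outgoing fermions, and hence with the transmission amplitude. For a fermion of large velocity $k$ and an impurity of momentum $P$ and mass $M$, this amplitude should be

$$1+\frac{V}{i(k-P/M)-V}=1+\frac{V}{ik-V}-\frac{iV}{Mk^2}P+\cdots .$$

The last term is a Doppler shift. It forces $Q$ to commute with $P$, and little is then left for $Q$ to be. The mass enters twice. The formula must survive the presence of the gas, for which we need $M\neq m$. The impurity must also be unable to catch the probe later, for which we need $M>m$.

Several ingredients have a long history. Incoming and outgoing particles underlie the ergodic theory of classical particles coupled to an ideal gas [12], and Robinson's approach to return to equilibrium [13]. Fast probes are familiar from inverse scattering [14]. We also use propagation observables [15], complex boosts [16], and the entropy inequality as it is used for hydrodynamic limits [17].

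Section 2 states the result, and Section 3 collects what can be learned from equilibrium alone. Section 4 follows the probe, and Section 5 draws the consequences.

## 2. A heavy impurity

### 2.1 A model system

Set $\hbar=m=1$. On a ring of length $L$, take

$$H=\frac{P^2}{2M}+\int dx\,\psi^\dagger(x)\,h\,\psi(x)+V\psi^\dagger(X)\psi(X),\qquad h=-\tfrac12\partial_x^2-\mu ,\tag{1}$$

defined as a quadratic form. Here $X$ is the position of the impurity, and we abbreviate $\psi(X)$ to $\psi$. Write $\rho=e^{-\beta H}/Z$ and $\alpha_t(A)=e^{iHt}Ae^{-iHt}$. A subscript $0$ refers to $V=0$.

A flux $qL$ felt only by the impurity replaces $P$ by $P-q$, giving a Hamiltonian $H(q)$. Let $E_n(q)$ be its eigenvalues, chosen analytic in $q$, and $p_n$ their Boltzmann weights. The Kohn formula for the Drude weight is [2,3,6]

$$D_L=M\sum_np_nE_n''(0)=-\frac M\beta\,\partial_q^2\log Z(q)\Big|_{q=0}+\frac\beta M\sum_np_n\langle n|P|n\rangle^2 .\tag{2}$$

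By a *local observable* we mean a polynomial, even in the fermions, in the operators $e^{iaP}$, $c(g)=\int dr\,\bar g(r)\psi(X+r)$ and $c^\dagger(g)$, with $g\in C_c^\infty$. In the thermal representation of the infinite gas these generate a von Neumann algebra $\mathfrak M$. Its elements are limits of local observables, with no requirement on how fast their tails decay.

**Theorem.** *Let $M>1$, $V\in\mathbb R\setminus\{0\}$, $0<\beta<\infty$ and $\mu\in\mathbb R$. As $L\to\infty$, the Gibbs state and the dynamics converge to a state $\omega$ and an automorphism group $\alpha_t$ of $\mathfrak M$, with the following properties.*

*(i) Every $Q\in\mathfrak M$ with $\alpha_t(Q)=Q$ for all $t$ is a multiple of the identity.*

*(ii) For every normal state $\nu$ and every $A\in\mathfrak M$,*
$$\lim_{T\to\infty}\frac1T\int_0^Tdt\,|\nu(\alpha_t(A))-\omega(A)|^2=0 .$$

*(iii) The Drude weight vanishes in either order of limits:*
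$$\lim_{T\to\infty}\lim_{L\to\infty}\frac1T\int_0^Tdt\,\langle P(t)P(0)\rangle=0,\qquad \lim_{L\to\infty}D_L=0 .$$

Part (ii) includes the quench in which an arbitrary impurity wavepacket is placed in the undisturbed thermal gas.

### 2.2 Some conventions

It is convenient to work with square roots of density matrices. A *vector* is a Hilbert–Schmidt operator, with $\langle\Phi,\Psi\rangle=\mathrm{Tr}\,\Phi^\dagger\Psi$. Observables act from the left, and $\Xi_t=e^{-iHt}\Xi$. We write $[\Xi]$ for the average of $\Xi\Xi^\dagger$ over translations of the whole system, and put $\tilde\rho=L\rho$.

A vector is *tempered* if $[\Xi]\le C\rho$. This property is preserved in time, and it implies $\|A\Xi\|^2\le C\|A\rho^{1/2}\|^2$ for translation invariant $A$.

A vector is *localized* if it has the form $\tilde\rho^{1/2}1_I(X)A$, with $I$ a fixed bounded interval and $\|A\|\le C$. Localized vectors are tempered.

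Constants may depend on $M,V,\beta,\mu$, but never on $L$, which is always sent to infinity first. Wavepackets are periodized, and the wavenumber $k$ below is rounded to a multiple of $2\pi/L$.

## 3. What equilibrium tells us

### 3.1 Entropy controls the contact interaction

For a unit vector $\Xi$, let $\mathcal E_0$ and $\mathcal E$ be the relative entropies of $[\Xi]$ with respect to $\rho_0$ and $\rho$. For a kernel $u(x,X)$ put $a^\dagger[u]=\int dx\,u(x,X)\psi^\dagger(x)$. Let $\|u\|_*$ be the least constant such that, for all $X$ and $v$,

$$\Big|\int dr\,\bar u(X+r,X)v(r)\Big|^2\le\|u\|_*^2\int dr\,\frac{|v|^2+|v'|^2}{1+r^2}.$$

The basic estimate is

$$\|a[u]\Xi\|^2\le C\|u\|_*^2(1+\mathcal E_0).\tag{3}$$

To see this, let $N_j$ be the integral of $\psi^\dagger(x)\psi(x)+\partial\psi^\dagger(x)\partial\psi(x)$ over $x-X\in[j,j+1]$. The Gibbs variational principle gives
$$\tfrac\beta4\langle N_j\rangle\le\mathcal E_0+\log\mathrm{Tr}\,e^{\log\rho_0+\beta N_j/4}.$$
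By the Golden–Thompson inequality the last trace is bounded by the same expression for the gas alone, with $X$ fixed. This is a free fermion problem. Imposing Neumann conditions at both ends of the cell increases its partition function. The cell then contributes a constant factor. By comparison of eigenvalues, the rest of the ring contributes at most a constant times the partition function of the whole ring. Thus $\langle N_j\rangle\le C(1+\mathcal E_0)$, and summing with weights $(1+j^2)^{-1}$ proves Eq. (3).

We use Eq. (3) in two ways. First, integration by parts gives

$$\|e^{i\kappa r}w(r)\|_*\le\frac C{|\kappa|}\Big(\|(1+|r|)w\|_2+\int(1+|r|)\,|dw|\Big),\qquad r=x-X,\tag{4}$$

so fast modes are nearly empty. Second, let $\psi_\Lambda$ be $\psi$ smoothed over a distance $1/\Lambda\le1$. Then

$$\|\psi_\Lambda\|^2\le C\Lambda,\qquad\|(\psi-\psi_\Lambda)\Xi\|^2\le\frac{C(1+\mathcal E_0)}\Lambda,\qquad\|\psi\Xi\|^2\le C(1+\mathcal E_0)^{1/2},\tag{5}$$

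where the third bound follows by optimizing $\Lambda$ in the first two.

Now $\mathcal E=\mathcal E_0+\beta V\|\psi\Xi\|^2+\log(Z/Z_0)$. Evaluating this in the states $\rho$ and $\rho_0$ shows that $|\log(Z/Z_0)|\le C$. Consequently, for every $0<\lambda<1$,

$$|\mathcal E-\mathcal E_0|\le C(1+\mathcal E_0)^{1/2},\qquad\frac{\lambda\beta}{2M}\|P\Xi\|^2\le\mathcal E+C_\lambda .\tag{6}$$

The second bound combines the first with the variational principle for $P^2$ in the state $\rho_0$. These arguments apply uniformly with any real flux, so $Z(q)\le CZ$. They also apply uniformly to the Hamiltonians $H_\Lambda$ with interaction $V\psi_\Lambda^\dagger\psi_\Lambda$.

For $E\ge1$, let $\mathcal S(E)$ be the closed convex hull of the vectors $z\Xi$ with $\|\Xi\|=1$, $|z|\le1$ and $|z|^2\mathcal E_0\le E$. Equations (3) and (5) hold on this set with $E$ in place of $\mathcal E_0$. By Eq. (6), a vector of norm at most one with $[\Xi]\le e^E\rho$ lies in $\mathcal S(CE)$. Evolution with $H$, $H_\Lambda$ or $H_0$ maps $\mathcal S(E)$ into $\mathcal S(CE)$, uniformly in time.

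A unitary that is translation invariant up to a phase changes $\mathcal E_0$ by $\beta$ times the change in $\langle H_0\rangle$. This applies to $e^{iqX}$, to unitary functions of $P$, and to the Majorana operators $c(g)+c^\dagger(g)$ with $\|g\|_2=1$. Taking linear combinations, we see that a local observable maps $\mathcal S(C)$ into a multiple of some $\mathcal S(C')$.

Finally, let $A$ be a translation invariant contraction. The variational principle and the Golden–Thompson inequality, applied to multiples of $A^\dagger A$, give

$$\|A\Xi\|^2\le\frac{CE}{\log(1+\|A\rho_0^{1/2}\|^{-2})},\qquad\Xi\in\mathcal S(E).\tag{7}$$

The same holds with $\rho$ in place of $\rho_0$.

### 3.2 The momentum tail

Contact interactions produce a $P^{-4}$ tail in the momentum distribution [18]. We need the corresponding upper bound and a consequence of it:

$$\|1_{|P|>K}P\rho^{1/2}\|\le CK^{-1/2},\qquad\|(\alpha_t(P)-P)\rho^{1/2}\|\le C|t|^{1/6}.\tag{8}$$

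Let $\Pi=1_{|P|>K}$, $\varpi=\mathrm{Tr}\,\Pi\rho$ and $\Xi=\varpi^{-1/2}\Pi\rho^{1/2}$. Convexity gives $\mathrm{Tr}\,\Pi\rho\Pi\log(\Pi\rho\Pi)\le\mathrm{Tr}\,\Pi\rho\log\rho$. Since $\Pi$ commutes with $H_0$, it follows that

$$\varpi(\mathcal E+\log\varpi)\le\beta|V|\big(\varpi\|\psi\Xi\|^2+\varpi^{1/2}\|\psi\Xi\|\,\|\psi\rho^{1/2}\|\big).$$

For large $K$, Eq. (6) gives $\mathcal E\ge cK^2$. Either $\varpi\le e^{-\mathcal E/2}$, or Eq. (5) yields $\varpi\le C\mathcal E^{-3/2}$. In both cases $\varpi\le CK^{-3}$, and a dyadic sum gives the first bound.

For a unitary $U(P)$, Duhamel's formula and Eq. (5) give $\|(\alpha_t(U)-U)\rho^{1/2}\|^2\le C|t|$. The operator $P1_{|P|\le K}/K$ is the mean of two such unitaries. Taking $K=|t|^{-1/3}$ proves the second bound.

### 3.3 How far can the impurity travel?

The tail in Eq. (8) is virtual and does not produce rapid motion. Let $I$ be a bounded interval, $J$ a set at distance $y$ from it, and $0<\theta\le1$. For large $L$ the Schatten norm obeys

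$$\|1_J(X)e^{-iHt}\tilde\rho^{\,\theta/2}1_I(X)\|_{2/\theta}\le C|I|^{\theta/2}\exp\Big(-\frac{\theta\beta My^2}{4t^2+\theta^2\beta^2}\Big).\tag{9}$$

To derive this, put $a=\theta\beta/2$, $z=a+it$ and $G(q)=(L/Z)^{\theta/2}e^{-zH(q)}$, with complex $q=\vartheta+i\lambda$. Completing the square gives
$$\mathrm{Re}\,zH(q)=aH(q')-\frac{\lambda^2|z|^2}{2Ma}$$
for a real $q'$.

A sectorial operator $\mathcal K$ satisfies $\|e^{-\mathcal K}\|_p\le\|e^{-\mathrm{Re}\,\mathcal K}\|_p$. Indeed, the operator norm bound on each exterior power gives weak log-majorization of the singular values. Also, Jensen's trace inequality gives $\|G1_I\|_p\le(|I|/L)^{1/p}\|G\|_p$ for translation invariant $G$ and $p\ge2$. Hence

$$\|G(q)1_I\|_{2/\theta}\le C|I|^{\theta/2}e^{\lambda^2|z|^2/2Ma}.$$

The function $1_Je^{-iqX}G(q)e^{iqX}1_I$ is entire in $q$, with period $2\pi/L$. Treat separately the parts of $J$ on either side of $I$. Shifting the contour bounds the $n$th Fourier coefficient by the last display times $e^{-|\lambda|\,\mathrm{dist}(J+nL,I)}$. Optimizing $\lambda$ and summing the coefficients at $q=0$ gives Eq. (9).

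We shall also have to move observables past the density matrix. For a Gaussian $g$, a comparison of matrix elements in the energy basis gives

$$\int ds\,g(s)\,\alpha_s(A)\,\tilde\rho^{\,\theta/2}=\tilde\rho^{\,\theta/2}\int ds\,g(s+i\theta\beta/2)\,\alpha_s(A).\tag{10}$$

From now on $g$ is the normalized Gaussian of unit width, so that $|g(s+i\beta/2)|=Cg(s)$.

### 3.4 The thermodynamic limit

We use standard facts about von Neumann algebras and KMS states [19]. The algebra $\mathfrak M$ is the even part of the crossed product of the gas algebra by translations. Equivalently, it consists of the even, translation invariant operators of impurity and gas, so the free dynamics preserves it. The free state is faithful and normal, with
$$\omega_0(e^{iaP}G)=e^{-Ma^2/2\beta}\omega_{\rm gas}(G)$$
for a fermion polynomial $G$. By Wick's theorem, the free time-dependent correlations of local observables on the ring are Riemann sums converging to those of $\omega_0$.

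Say that a bounded sequence $A_L$ of translation invariant operators *converges* to $A\in\mathfrak M$ if the same uniformly bounded local observables approximate both $A$ and, for large $L$, $A_L$ arbitrarily well. The error is measured by $\langle B^\dagger B+BB^\dagger\rangle_0$, where $B$ is the difference. By Eq. (7) this notion respects products, and it is unchanged if $\rho$ replaces $\rho_0$ on the ring.

The cocycle $e^{iH_\Lambda t}e^{-iH_0t}$ converges by its Dyson series. For $\Xi\in\mathcal S(C)$, Duhamel's formula and Eq. (5) give

$$\|(e^{-iHt}-e^{-iH_\Lambda t})\Xi\|^2\le C|t|\Lambda^{-1/2},\qquad\|(e^{-iHt}-e^{-iH_0t})\Xi\|^2\le C|t| .\tag{11}$$

Therefore $e^{iHt}e^{-iH_0t}$ converges to a continuous unitary cocycle $u(t)\in\mathfrak M$, which defines $\alpha_t$.

Along any ultrafilter in $L$, the states $\rho$ have a limit $\omega$. It is normal and faithful by Eq. (7) and its counterpart for $\rho$. The KMS condition passes to the limit, as do the correlation functions inside the KMS strip. We fix such a limit, with cyclic vector $\Omega$, and show at the end that it is unique.

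## 4. A fast fermion as a probe

Let $f(x)=e^{ikx}\varphi(x)$, where $\varphi$ is real, even and normalized, with $\hat\varphi\in C_c^\infty(-1,1)$. Put

$$f_t=e^{-iht}f,\qquad b(t)=\alpha_t(a^\dagger(f_t)),\qquad b_\pm=\frac1T\int_0^Tdt\,b(\pm t),\qquad\sigma=\frac V{ik-V}.$$

The operators $b_-$ and $b_+$ create the probe in the distant past and future. Limits are taken in the order $L\to\infty$, $T\to\infty$, $k\to\infty$. Our aim is to show that

$$\langle b_+\Phi,b_-\Psi\rangle=(1+\sigma)\langle\Phi,\Psi\rangle-\frac{iV}{Mk^2}\langle\Phi,P\Psi\rangle+o(k^{-2})\tag{12}$$

whenever one of the two vectors is localized and the other is tempered. The error depends only on the interval and constants in those definitions. It matters that one vector need not be localized, since we shall know nothing about the tails of $Q$.

Time reversal combined with reflection fixes $H$, $P$ and $f$, and exchanges $b(t)$ with $b(-t)$. We may therefore suppose that $\Psi$ is the localized vector.

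Since $M>1$, we can fix $\gamma\in(\frac12,1)$ with $M\gamma^2>1$. With $\delta>0$ a small constant, set

$$R=k^\delta,\qquad\ell=R^{-2},\qquad\tau=R/k,\qquad t_-=-4\tau,\qquad t_+=\frac{10\tau}{1-\gamma}.$$

Exponents in factors $R^C$ do not depend on $\delta$. We write $\approx$ for equality up to $O(k^{-n})$ for every $n$.

### 4.1 Dressing the wavepacket

A fermion reflected from an impurity at rest has momentum $k'=k(1-M)/(1+M)$. Let $\kappa=k$ for $r>0$ and $\kappa=k'$ for $r<0$. We attach a short piece of outgoing wave to the packet:

$$A_t=a^\dagger[f_t(x)+y_t(x,X)],\qquad y_t=\sigma f_t(X)e^{i\kappa r}\chi(r/\ell).$$

Here $\chi$ is smooth, equals one on $[-3,3]$, and vanishes outside $[-4,4]$. The incoming version $A'_t$ has $\bar\sigma$ in place of $\sigma$ and the two values of $\kappa$ exchanged. Its cutoff equals one on $[-1,1]$ and vanishes outside $[-2,2]$.

Define $\mathcal R_t=[H,A_t]-i\partial_tA_t$, so that $\partial_t\alpha_t(A_t)=i\alpha_t(\mathcal R_t)$, and define $\mathcal R'_t$ likewise. As quadratic forms,

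$$[H,a^\dagger[u]]=a^\dagger\Big[\Big(h_x-\frac{\partial_X^2}{2M}+V\delta(r)\Big)u\Big]+a^\dagger[-i\partial_Xu]\frac PM .\tag{13}$$

The $\delta$-functions in $\mathcal R_t$ cancel because $V(1+\sigma)=ik\sigma$. The terms of order $\sigma k^2$ cancel because $\kappa^2+(k-\kappa)^2/M=k^2$. What remains is a finite sum of terms

$$a^\dagger[e^{ikX+i\kappa r}w(r)]\,F(X)P^j,\qquad j=0,1.\tag{14}$$

Each $F$ is the envelope $e^{-ikX}f_t(X)$ or one of its derivatives. It has Fourier support in $[-1,1]$ and decays rapidly away from $X=kt$, uniformly for $|t|\le1$.

Each $w$ lives on one side of $r=0$, within $|r|\le4\ell$. There are two kinds of term:

- *Edge terms* come from one derivative of the cutoff, multiplied by $\sigma k$. Their size and total variation are $O(1/\ell)$, and they are supported in $3\ell\le|r|\le4\ell$.
- All other terms have size and total variation $O(1)$.

The relative velocity $v=\kappa-(k-\kappa)/M$ equals $k$ for $r>0$ and $-k$ for $r<0$, so every term moves outward. The operator $\mathcal R'_t$ also has the form (14), with its edge terms in $\ell\le|r|\le2\ell$.

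By Eq. (9), $\Psi_t$ has Gaussian tails in $X$ for $|t|\le1$. By Eq. (8) and the Fourier support of $F$,
$$\|PF\Psi_t\|\le K\|F\Psi_t\|+CK^{-1/2}\qquad(K\ge2).$$
Thus $\mathcal R_t\Psi_t\approx0$ while the packet is at least $3R$ from the origin, and

$$b(t)\Psi\approx\alpha_t(A_t)\Psi\approx b(t_-)\Psi\qquad(|t-t_-|\le\tau).\tag{15}$$

The annihilation operator needs no dressing, since

$$\partial_tb(t)^\dagger=-iV\alpha_t\big(\bar f_t(X)\psi\big)\tag{16}$$

is controlled by Eq. (5). In particular $b(t)^\dagger\Psi\approx b(t_\pm)^\dagger\Psi$ for $|t-t_\pm|\le\tau$.

### 4.2 Making a getaway

The probe brings an energy $k^2/2$. Even if all of it went to the impurity, the resulting speed would be only $k/\sqrt M$. We now turn this remark into an estimate.

Let $g_0$ be the normalized Gaussian of width $R^{1/4}/k$. By Eq. (15),

$$\Upsilon:=\int ds\,g_0(s)\,\alpha_{t_-+s}(1_{|X|\le R})\,b(t_-+s)\Psi\approx b(t_-)\Psi .$$

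Write $\Psi=\tilde\rho^{1/2}1_IA$. The contour shift of Eq. (10), applied also to $f_s$, gives

$$\Upsilon=\int ds\,g_0\Big(s+\frac{i\theta\beta}2\Big)\,\tilde\rho^{\,\theta/2}\,\alpha_{t_-+s}\Big(1_{|X|\le R}\,a^\dagger(e^{\theta\beta h/2}f_{t_-+s})\Big)\,\tilde\rho^{\,(1-\theta)/2}1_IA .\tag{17}$$

The creation operator and the shifted Gaussian together cost a factor $\exp[\theta\beta k^2(1+o(1))/4]$. Taking $\theta=1$, we find

$$\Upsilon=\tilde\rho^{1/2}B_\Upsilon,\qquad\|B_\Upsilon\|\le e^{\beta k^2/4+o(k^2)},\qquad[\Upsilon]\le e^{Ck^2}\rho .\tag{18}$$

For an annihilation operator the same manipulation produces $e^{-\beta h/2}$ instead. Hence

$$b(t_\pm)^\dagger\Psi\approx0.\tag{19}$$

Next put $\Delta=\max(|t-t_-|,\tau)$. We claim that

$$\|1_{|X|>R+\gamma k\Delta}\Upsilon_t\|\le e^{-c\theta k^2},\qquad\theta=\begin{cases}R/k^2,&\Delta\le k,\\ 1,&\Delta>k.\end{cases}\tag{20}$$

Apply Hölder's inequality to Eq. (17), using $\|\tilde\rho^{(1-\theta)/2}1_I\|_{2/(1-\theta)}\le C$. Choose $c_1>0$ with $(1+c_1)^2<M\gamma^2$. For $|s|\le c_1\Delta$, Eq. (9) and $\theta\ll\Delta$ give the total exponent

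$$\frac{\theta\beta k^2}4\Big(1-\frac{M\gamma^2}{(1+c_1)^2}+o(1)\Big)<0 .$$

The remaining $s$ have weight at most $\exp(-c\Delta^2k^2/\sqrt R)$. This overwhelms $e^{\theta\beta k^2/4}$ in both cases and proves Eq. (20).

For $t\le t_-$ and for $t\ge t_+$, the packet is at least $ck|t|$ from the region $|X|\le R+\gamma k\Delta$. Optimizing $\Lambda$ in Eq. (5), and using Eq. (18), gives
$$\|\bar f_t(X)\psi\Upsilon_t\|\le Ck^{1/2}\|f_t(X)\Upsilon_t\|^{1/2}.$$
Now put

$$d=e^{\eta k^2},\qquad t_1=d^5,$$

with $\eta>0$ sufficiently small. Integrating Eq. (16), we obtain

$$b(\pm t_1)^\dagger\Upsilon\approx b(t_\pm)^\dagger\Upsilon .\tag{21}$$

### 4.3 Staying away forever

An exponentially long time is not enough, because $Q$ may have arbitrarily slow tails. Nor can we keep integrating Eq. (16), since the bound (20) does not decay with $t$. Instead we use a continuity equation. Collisions continually alter the modes that lie behind the impurity, and we ask how much of this disturbance can accumulate in front of it.

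Let $e(x)$ be $e^{ikx}$ times a fixed Schwartz function, with $\hat e=1$ on $[k-1,k+1]$ and $\hat e=0$ outside $[k-2,k+2]$. Put $e_t=e^{-iht}e$ and

$$\Xi^t(x)=\rho^{1/2}\big[\alpha_t\big(a^\dagger(e_t(\cdot-x))\big)-a^\dagger(e(\cdot-x))\big].$$

We regard this as a vector with an extra coordinate $x$, so that norms now include $\int dx$. As before $r=x-X$, with $X$ acting from the left. The momentum $\hat p=-i\partial_x$ takes values in $[-k-2,-k+2]$.

Since the bracket is bounded, $\|1_I(r)\Xi^t\|^2\le C|I|$. Define the time-averaged mass

$$\mathfrak m(I)=\frac1T\int_0^Tdt\,\|1_I(r)\Xi^t\|^2 .$$

Fix $c_0>0$ with $1+c_0<M\gamma^2$, and put $\varepsilon=e^{-(1+c_0)\beta k^2/2}$. We shall show that the mass far in front of the impurity is at most $d^C\varepsilon$. Exponents in factors $d^C$ do not depend on $\eta$, and $I^+$ denotes the $d$-neighborhood of $I$.

*The equation of motion.* Introduce the unitary group $U_s\Xi=e^{-ih_xs}e^{iHs}\Xi e^{-iHs}$. The adjoint of Eq. (16) gives

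$$\Xi^t=\int_0^tds\,U_s\Sigma,\qquad U_s\Sigma(x)=iV\rho^{1/2}e^{iHs}e_s(X-x)\psi^\dagger e^{-iHs}.$$

The source is concentrated near $r=0$. Precisely, $\|1_{|r|\ge y}U_s\Sigma\|=O(y^{-\infty})$ for $y\ge d$ and $|s|\le\sqrt d$. To check this, replace $\psi$ by $\psi_\Lambda$ with $\Lambda$ a high power of $y$, and use Eqs. (5) and (9) and the decay of $e_s$.

On the relevant momentum band, the kernel of $e^{ihs}$ has $O(d^{-\infty})$ tails beyond distance $d$ when $|s|\le\sqrt d$. Also $U_s\Xi^t=\Xi^{t+s}-\Xi^s$. For intervals $I\subset[2d,\infty)$ of length at most $d^6$, and for large $T$, it follows that

$$\frac1T\int_0^Tdt\int ds\,g(s)\,\|1_I(r)e^{-iHs}\Xi^t\|^2\le\mathfrak m(I^+)+O(d^{-\infty}).\tag{22}$$

*The current.* Any vector with $[\Xi]\le N\rho$ has $\mathcal E\le\log(N/\|\Xi\|^2)$ after normalization. Use Eq. (6) with $\lambda M\gamma^2>1+c_0$. Either $\|P\Xi\|\le M\gamma k\|\Xi\|$, or $\|\Xi\|^2\le CNe^{-\lambda\beta M\gamma^2k^2/2}$. In both cases, for large $k$,

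$$\|\Xi\|\,\|P\Xi\|/M\le\gamma k\|\Xi\|^2+N\varepsilon .\tag{23}$$

We need a local version of this inequality. Let $\chi_y(r)$ be the trapezoid equal to one on $[y,y+d^2]$ and supported in $S=[y-1,y+d^2+1]$. Set

$$\Xi'=\int ds\,g(s)\,\alpha_s\big(1_{S^+}(r)\big)\,\Xi^t .$$

Equation (10) and the Cauchy–Schwarz inequality give $\int dx\,\Xi'\Xi'^\dagger\le Cd^2\rho$. Equations (10) and (9) give $\|1_S(\Xi^t-\Xi')\|=O(d^{-\infty})$.

Both $\|\chi_yP\Xi^t\|$ and $\|P\chi_y\Xi'\|$ are $O(d)$. We may therefore replace $\Xi^t$ by $\Xi'$ in $\langle\Xi^t,\chi_yP\Xi^t\rangle$, at a cost $O(d^{-\infty})$. We then apply Eq. (23) to $\Xi'$, and bound the time average of $\|\Xi'\|^2$ by Eq. (22).

As for the motion in $x$, the operator $\hat p+k$ can be cut off to a multiplier of norm at most $3$ with a rapidly decaying kernel. Let $\mathfrak j(y)$ be the time average of $\mathrm{Re}\langle\Xi^t,\chi_y(\hat p+P/M)\Xi^t\rangle$. For $y\ge4d$ we have shown that

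$$\mathfrak j(y)\le-k\,\mathfrak m([y,y+d^2])+(\gamma k+3)\,\mathfrak m([y-3d,y+d^2+3d])+d^C\varepsilon .\tag{24}$$

For all $y$ we have the crude bound $|\mathfrak j(y)|\le d^C$.

*The balance.* Take $d^4\le y_0\le2d^6$, and define

$$\zeta(y)=e^{-|y-y_0|/d^3},\qquad W(r)=\int_{-\infty}^rdr'\int dy\,\zeta(y)\chi_y(r')\ge0 .$$

Then

$$\partial_t\langle\Xi^t,W\Xi^t\rangle=\mathrm{Re}\langle\Xi^t,W'(\hat p+P/M)\Xi^t\rangle+2\,\mathrm{Re}\langle\Xi^t,W\Sigma\rangle .$$

On the ring we cut $W$ off smoothly on the scale $L$. The extra term is $O(L^{-1/2})$ at fixed $t$ and $k$, because $\|\Xi^t\|\le Ct$ and $\|P\Xi^t\|\le C\sqrt L$. The source term is $O(d^{-\infty})$, since $W=O(d^{-\infty})$ for $r\le y_0/2$.

The quantity $\langle\Xi^t,W\Xi^t\rangle$ starts at zero and stays nonnegative. Hence $\int dy\,\zeta(y)\mathfrak j(y)\ge-O(d^{-\infty})$.

After integration against $\zeta$, each of the two masses in Eq. (24) becomes $d^2(1+O(1/d))\int\zeta\,d\mathfrak m$. The region $y<4d$ contributes only $O(d^{-\infty})$. Since $\gamma<1$, we conclude that $\int\zeta\,d\mathfrak m\le d^C\varepsilon$. Varying $y_0$ gives

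$$\mathfrak m([d^4,d^6]^+)\le d^C\varepsilon .\tag{25}$$

*Back to the probe.* Let $J=[-\gamma'kt_1,\gamma'kt_1]$ with $\gamma<\gamma'<1$. By Eqs. (20), (18) and (10),

$$\Upsilon\approx\int ds\,g(s)\,\alpha_{t_1+s}(1_J(X))\Upsilon=\int ds\,g(s+i\beta/2)\,\tilde\rho^{1/2}\alpha_{t_1+s}(1_J(X))B_\Upsilon .$$

We also have $f_{t_1}=\int dx\,f_{t_1}(x)e(\cdot-x)$. Taking adjoints and using translation invariance, we find, up to a negligible error,

$$\|(b(t_1+t)-b(t_1))^\dagger\Upsilon\|\le C\|B_\Upsilon\|\int dx\,|f_{t_1}(x)|\int ds\,g(s)\,\|1_{x-J}(r)e^{-iHs}\Xi^t\| .$$

Apart from $O(d^{-\infty})$ tails, $x$ lies in $[(k-2)t_1,(k+2)t_1]$, where $x-J\subset[d^4,d^6]$. By Eqs. (22) and (25), the time average of the right side is at most

$$d^Ce^{\beta k^2/4+o(k^2)}\sqrt\varepsilon=d^Ce^{-c_0\beta k^2/4+o(k^2)},$$

which is negligible for small $\eta$. The estimate (25) for negative times follows by symmetry. Together with Eq. (21) this gives

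$$\frac1T\int_0^Tdt\,\|(b(\pm t)-b(t_\pm))^\dagger\Upsilon\|\approx0,\qquad\frac1T\int_0^Tdt\,\|b(-t)\Psi-\Upsilon\|\approx0 .\tag{26}$$

The second statement follows from the first. Indeed, Eq. (19) gives $\langle b(-t)\Psi,\Upsilon\rangle\approx\|b(t_-)\Psi\|^2\approx\|\Psi\|^2$ on average, and neither vector is longer than $\Psi$.

### 4.4 The Doppler shift

Only the short interval $[t_-,t_+]$ is now left. By Eq. (26), the left side of Eq. (12) is $\approx\langle b(t_+)\Phi,\Upsilon\rangle$. Equation (20) gives $f_{t_+}(X)\Upsilon_{t_+}\approx0$, so we may replace $b(t_+)$ by $\alpha_{t_+}(A'_{t_+})$. Equation (15) replaces $\Upsilon$ by $\alpha_{t_-}(A_{t_-})\Psi$.

Integrating the equations of motion for $A$ and $A'$, and using Eq. (19) in the boundary term, we obtain

$$\langle b_+\Phi,b_-\Psi\rangle\approx\langle\Phi,\Psi\rangle-i\int_{t_-}^{t_+}dt\,\langle A'_t\Phi_t,\mathcal R_t\Psi_t\rangle-\int_{t_-}^{t_+}dt\int_t^{t_+}dt'\,\langle\mathcal R'_{t'}\Phi_{t'},e^{-iH(t'-t)}\mathcal R_t\Psi_t\rangle .\tag{27}$$

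*The double integral is $o(k^{-2})$.* Take one term (14) on each side, with profiles $w$ in the ket and $\tilde w$ in the bra. With $K=R^{14}$, replace $P$ by $P1_{|P|\le K}$ and smooth both profiles over a distance $1/K$. By Eq. (8) and the bounds on the variation of the profiles, the total cost is $C\tau^2\ell^{-2}K^{-1/2}=C/(Rk^2)$.

The ket is now $\Xi=a^\dagger[e^{ikX+i\kappa r}w]\Theta$. Here $\|\Theta\|\le C$, and $\Theta$ is supported in $|P|\le K+1$. Expanding in unitaries as in Section 3.1 shows that $\Theta\in R^C\mathcal S(C)$ and $\Xi\in R^C\mathcal S(Ck^2)$.

Compare $\Xi_s$ with the free flight

$$\Xi^{\rm free}_s=e^{-i(k^2/2-\mu)s}\,a^\dagger[e^{ikX+i\kappa r}w(r-vs)]\,\Theta(s),\qquad\Theta(s)=e^{-is[H_0+(k-\kappa)P/M]}\Theta .$$

The generator of $\Theta(s)$ commutes with $\rho_0$, so $\Theta(s)\in R^C\mathcal S(C)$. Anticommuting $\psi$ past the creation operator then gives $\|\psi\Xi_s^{\rm free}\|\le R^C$.

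In Eq. (13) with $V=0$, all terms containing a positive power of $k$ cancel for this choice, leaving $\|(i\partial_s-H_0)\Xi_s^{\rm free}\|\le R^C$. Finally, Eq. (5) gives $\|\psi\Xi_s\|\le R^Ck^{1/2}$. Thus

$$\partial_s\|\Xi_s-\Xi_s^{\rm free}\|^2\le R^Ck^{1/2},\qquad\|\Xi_s-\Xi_s^{\rm free}\|\le R^Ck^{-1/4}\quad(0\le s\le C\tau).$$

In the overlap of the bra with $\Xi_s^{\rm free}$, anticommute the two fermion operators. The uncontracted part contains a fast annihilation operator acting on $\Theta(s)$. It is $O(R^C/k)$ by Eqs. (3) and (4), because *both* $k$ and $|k'|$ are of order $k$. These two errors contribute $R^C\tau^2k^{-1/4}=o(k^{-2})$ if $\delta$ is small.

The contraction is bounded by $C\int dr\,|\tilde w(r)w(r-vs)|$. It vanishes for two edge terms, since $w$ starts outside the support of $\tilde w$ and moves outward. In every other case its integral over $s$ is at most $C\|\tilde w\|_1\|w\|_1/k\le C\ell/k$. The remaining integral over $t$ gives $C\tau\ell/k=C/(Rk^2)$, as required.

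*The single integral.* Again we anticommute the two fermion operators. The uncontracted part is a product of two small factors. The annihilation operator from $\mathcal R_t$ acts on $\Phi_t$ and gives $R^C/k$.

For the other factor, Eqs. (3), (4) and (9) give $\|a(f_t)\Psi_t\|\le CR/k$. Since $a(f_t)$ commutes with $P$, cutting at $|P|=k^{2/3}$ and using Eq. (8) gives $\|A_t'^\dagger P^j\Psi_t\|\le CRk^{-1/3}$. The time integral of the product is $o(k^{-2})$.

In the contraction, the scattered wave in $A'_t$ misses the edge terms of $\mathcal R_t$, so it contributes only $O(\tau\ell/k)$. The contraction with $f_t$ follows exactly from Eq. (13). It is

$$V(1+\sigma)\pi_t+[H,\Gamma_t]-i\partial_t\Gamma_t,\qquad\pi_t=|f_t(X)|^2,\qquad\Gamma_t(X)=\int dx\,\bar f_t\,y_t .$$

The $\Gamma$ terms form a total derivative whose boundary values are negligible on $\Psi$. Therefore

$$\langle b_+\Phi,b_-\Psi\rangle=\langle\Phi,\Psi\rangle+\sigma k\langle\Phi,\mathcal T\Psi\rangle+o(k^{-2}),\qquad\mathcal T=\int_{t_-}^{t_+}dt\,\alpha_t(\pi_t).\tag{28}$$

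The operator $\mathcal T$ measures how long the packet overlaps the impurity. To evaluate it, let $\Pi_t=\int_X^\infty dx\,|f_t|^2$. Because $\varphi$ is real, the probability current of $f_t$ is $k|f_t|^2+O(\tau)$. Hence

$$\partial_t\alpha_t(\Pi_t)=\alpha_t\Big(k\pi_t-\frac PM\pi_t-\frac i{2M}\partial_X\pi_t\Big)+O(\tau).\tag{29}$$

Acting on $\Psi$, the operator $\alpha_t(\Pi_t)$ goes from $0$ to $1$ as $t$ runs from $t_-$ to $t_+$, up to negligible errors. A first consequence is that $k\mathcal T\Psi=\Psi+O(\tau)$ in norm.

Next, $\partial_t\alpha_t(\pi_t)\Psi=-k\alpha_t(\partial_X\pi_t)\Psi+O(1)$. The third term in Eq. (29) therefore integrates to $O(\tau/k)$ on $\Psi$. In the second term, Eq. (8) lets us replace $\alpha_t(P)\Phi$ by $P\Phi$, at an integrated cost $O(\tau^{7/6})$. We are left with

$$k\langle\Phi,\mathcal T\Psi\rangle=\langle\Phi,\Psi\rangle+\frac1{Mk}\langle\Phi,P\Psi\rangle+O(\tau^{7/6}).$$

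Since $\sigma=-iV/k+O(k^{-2})$, substitution in Eq. (28) proves Eq. (12).

## 5. Conservation laws and some consequences

### 5.1 A conserved quantity commutes with the momentum

Let $Q\in\mathfrak M$ be conserved. We may take it to be a self-adjoint contraction. Given $\xi>0$, Kaplansky's density theorem provides a local self-adjoint $B$ with $\|(B-Q)\Omega\|\le\xi$. Replacing $B$ by a suitable polynomial in $B$, we can arrange that it is a contraction on every ring.

As $L\to\infty$,

$$\|(\alpha_t(B)-B)\rho^{1/2}\|\le2\xi+o(1),\qquad\|[B,\rho^{1/2}]\|\le2\xi+o(1).\tag{30}$$

For the second bound, note that the limit is $\|(1-\Delta_\omega^{1/2})B\Omega\|$, where the modular operator $\Delta_\omega$ fixes $Q\Omega$.

Fix a local observable $Y$, and take the localized vectors
$$\Psi=\tilde\rho^{1/2}1_{[0,1]}(X),\qquad\Phi=\tilde\rho^{1/2}Y1_{[0,1]}(X).$$
Since $B$ is local and even, $\|[B,a^\dagger(f_t)]\|\le C_B\|f_t\|_\infty$, which tends to zero as the packet spreads. Write

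$$[B,b(t)]=(B-\alpha_t(B))\,b(t)+\alpha_t\big([B,a^\dagger(f_t)]\big)+b(t)\,(\alpha_t(B)-B).$$

In the first term we use Eq. (26) to replace $b(-t)\Psi$ by $\Upsilon$, and then apply Eqs. (18) and (30). After $L\to\infty$ and $T\to\infty$, this gives

$$\|[B,b_-]\Psi\|+\|[B,b_+]\Phi\|\le C_k\xi+O(k^{-\infty}),$$

where the bound for $\Phi$ follows by symmetry. Thus $\langle b_+B\Phi,b_-\Psi\rangle$ and $\langle b_+\Phi,b_-B\Psi\rangle$ agree to this accuracy.

By Eq. (30) we can move $B$ to the right of $\tilde\rho^{1/2}$ in $B\Phi$ and $B\Psi$, at a cost $C\xi$. The resulting vectors are tempered with constants *independent of $B$*. Apply Eq. (12) to both amplitudes. The terms proportional to $1+\sigma$ cancel up to $C\xi$, leaving

$$\frac{|V|}{Mk^2}\,\big|\langle B\Phi,P\Psi\rangle-\langle P\Phi,B\Psi\rangle\big|\le C_k\xi+o(k^{-2}).\tag{31}$$

As $L\to\infty$, right multiplication by $Y$ becomes an operator $Y'$ in the commutant $\mathfrak M'$, and such vectors $Y'\Omega$ are dense. The unbounded factor $P$ causes no difficulty, by Eq. (8). Letting $\xi\to0$ and then $k\to\infty$ in Eq. (31) gives

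$$\langle QY'\Omega,P\Omega\rangle=\langle PY'\Omega,Q\Omega\rangle .$$

A conserved operator has $Q\Omega\in\mathfrak M'\Omega$, and this space lies in the domain of $P$. Hence $PQ=QP$ on $\Omega$, and therefore on all of $\mathfrak M'\Omega$.

It remains to check the domains. If $A$ is local, Gaussian time averages of $\alpha_t(A)\Omega$ belong to $\mathfrak M'\Omega$. Section 3.1 gives $\sup_t\|P\alpha_t(A)\Omega\|<\infty$. Shrinking the Gaussian and taking weak limits, we obtain $PQA\Omega=QPA\Omega$. The vectors $A\Omega$ form a dense subspace of the domain of $P$ that is invariant under $e^{iaP}$, so they form a core. Thus $Q$ commutes with every $e^{iaP}$.

### 5.2 Nothing is left

Conjugation by $e^{iaP}$ translates the gas relative to the impurity and preserves $\omega_0$. Since correlations in the ideal gas decay, the average of $e^{ia'P}G$ over these translations is $\omega_{\rm gas}(G)e^{ia'P}$, in the Hilbert space of $\omega_0$. By the mean ergodic theorem and the faithfulness of $\omega_0$, it follows that

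$$Q=F(P)$$

for a bounded measurable function $F$. But then $Q$ is conserved by the free dynamics as well, so it commutes with the cocycle $u(t)$.

We now expand this statement to first order in time. On the ring, take $\Theta_i=F_i(P)B_i\rho_0^{1/2}$ for $i=1,2$. Here the $B_i$ are fixed local observables, and the $F_i$ are continuous, compactly supported and bounded by one. Then

$$\langle\Theta_1,(u(t)-1)\Theta_2\rangle=iV\int_0^tds\,\big\langle\psi\,e^{-iHs}\Theta_1e^{iH_0s},\ \psi\,e^{-iH_0s}\Theta_2e^{iH_0s}\big\rangle .$$

The two evolved vectors stay in a fixed multiple of $\mathcal S(C)$. By Eq. (11) they tend to $\Theta_1$ and $\Theta_2$ as $s\to0$, uniformly in $L$ and the $F_i$. Equation (5) then shows that the right side is $iVt\langle\psi\Theta_1,\psi\Theta_2\rangle+o(t)$, with the same uniformity.

Choose $B_1=c^\dagger(g_1)c(g_2)$ and $B_2=e^{iaP}$, and let $L\to\infty$. By Wick's theorem, the coefficient of $t$ in $\omega_0(B_1^\dagger[u(t),F(P)]B_2)$ is a nonzero constant times

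$$V\int dP\,dp\,dq\;e^{-\beta P^2/2M+iaP}\,\overline{\hat g_1(p)}\,\hat g_2(q)\,(1-n_p)\,n_q\,\big[F(P)-F(P-p+q)\big],\tag{32}$$

where $n_p$ is the Fermi function. Because the error is uniform, the expansion extends to measurable $F$ by bounded convergence.

Expression (32) must vanish for all $a$, $g_1$ and $g_2$. At nonzero temperature $0<n_p<1$, so $F$ is constant almost everywhere. This proves part (i) of the theorem.

### 5.3 Equilibration and the Drude weight

By part (i), time averages of any $A\in\mathfrak M$ converge strongly to $\omega(A)$ times the identity. The dynamics did not depend on the ultrafilter of Section 3.4, so neither does $\omega$. This establishes the convergence of the Gibbs states.

There are no oscillating observables either. Suppose that $\alpha_t(A)=e^{i\lambda t}A$ with $A\ne0$. Both $A^\dagger A$ and $AA^\dagger$ are conserved, so both equal $\|A\|^2$. The KMS condition then forces $\lambda=0$.

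Every eigenspace of the time evolution in the Hilbert space of $\omega$ is spanned by vectors $A\Omega$ of this kind, as one sees by taking time averages. So $\Omega$ is the only eigenvector. Wiener's theorem gives part (ii) for the states defined by vectors in $\mathfrak M'\Omega$, and these are norm dense among normal states.

Apply the mean ergodic theorem to $P\Omega$. Since $\omega(P)=0$ by parity, and Eq. (8) controls large momenta uniformly in $L$, we get

$$\lim_{T\to\infty}\lim_{L\to\infty}\Big\|\frac1T\int_0^Tdt\,\alpha_t(P)\,\rho^{1/2}\Big\|^2=0 .\tag{33}$$

This implies the first statement of part (iii). For every $T$, the squared norm in Eq. (33) is at least $\sum_np_n\langle n|P|n\rangle^2$. The second term of Eq. (2) therefore vanishes as $L\to\infty$.

For the first term, $Z(q)$ is entire with period $2\pi/L$. The estimates of Section 3.3 give $|Z(q)|\le CZ$ for $|\mathrm{Im}\,q|\le1$. Its $n$th Fourier coefficient is thus at most $CZe^{-|n|L}$, and $\partial_q^2\log Z\to0$. Hence $D_L\to0$, which completes the proof.

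It is instructive to see where the argument fails at the integrable point. At $M=m$ the reflected momentum $k'$ is zero. The reflected fermion then cannot be told apart from those already in the gas, and the uncontracted terms of Section 4.4 are no longer small. Physically, the impurity takes all the momentum of the probe and can hand all of it to another fermion, which continues in the probe's place. Any mass imbalance closes this channel once $k$ is large enough.

For a light impurity the channel is closed too, but the recoiling impurity can overtake the probe. The estimates of Sections 4.2 and 4.3 then fail, and we have no proof for $M<m$. The argument also gives no relaxation rate, and so does not show that the mobility is finite. These questions remain open, as does the original lattice problem, where no fast probes are available.
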